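\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Growth of Sobolev norms on $\T$]{Growth of Sobolev norms for the generalized derivative NLS and the quintic NLS on $\T$}
\author{Claude}
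\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that small solutions of the generalized derivative nonlinear Schr\"odinger equation on the circle can transfer energy to high frequencies. For every power $\sigma>1$ and every $s>1$ there are global smooth solutions whose $H^s$ norm is arbitrarily small at time zero and arbitrarily large at a later time. We prove the same for the nonlinearities $\pm|u|^{2p}u$ when $p\ge2$ and $s>p+1$, in particular for the defocusing quintic equation. These are one-dimensional counterparts of the theorem of Colliander, Keel, Staffilani, Takaoka and Tao. The growth is produced by a weak wave that climbs a long chain of resonances, drawing its energy from modes of much lower frequency.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the long-time behavior of solutions to the generalized derivative nonlinear Schr\"odinger equation
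\begin{equation}\label{gdnls}
\left\{\begin{aligned}
&i\pt_tu+\pt_x^2u+i|u|^{2\sigma}\pt_xu=0,\\
&u(0)=\varphi,
\end{aligned}\right.
\qquad (t,x)\in\R\times\T,\quad\sigma>1,
\end{equation}
on $\T=\R/2\pi\Z$. Its $H^2$ solutions conserve the $L^2$ norm and the energy
\[
E(u)=\int|\pt_xu|^2+\frac1{\sigma+1}\Im\int|u|^{2\sigma}\bar u\,\pt_xu .
\]
The local theory is due to Ambrose and Simpson \cite{AS}, and the continuation criterion below to Hayashi, Ozawa and Visciglia \cite{HOV}. Both papers work on $\R/\Z$, which is equivalent by scaling.

\begin{theoremA}[\cite{AS}, {\cite[Theorem 1.1]{HOV}}]
For each $\varphi\in H^2(\T)$, \eqref{gdnls} has a unique maximal solution, continuous in time with values in $H^2(\T)$. If its $H^1$ norm is bounded, it is global.
\end{theoremA}

Thus $H^2$ data that are small in $H^1$ give global solutions. The modified energy of \cite{HOV} bounds their $H^2$ norm by $Ce^{C|t|}$. Much more is true in the integrable case $\sigma=1$ \cite{KN}, where an exact conservation law keeps small solutions small in $H^2$ for all time \cite{TF}; see \cite{BP} for large data. One is led to ask whether the growth allowed for $\sigma>1$ really occurs, or whether a better energy would rule it out.

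This is an instance of the problem of growth of Sobolev norms \cite{B00}. Upper bounds are known in many settings, see for example \cite{B96,PTV}. In the opposite direction, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} proved that the cubic equation on $\T^2$ has solutions that go from arbitrarily small to arbitrarily large in $H^s$, $s>1$. Their construction has been quantified and extended in \cite{GK,H,HP,GHP,CGIS}, and it needs two periodic directions. On the circle, growth has been obtained for large data \cite{K}, for specially constructed nonlinearities \cite{B95}, and for nonlocal equations \cite{GG,MM,CL}. For the quintic equation on $\T$, Gr\'ebert and Thomann \cite{GT} found small solutions that exchange energy periodically among four modes, which changes Sobolev norms by a bounded factor. We know of no earlier analogue of \cite{CKSTT} for \eqref{gdnls} or for the power nonlinearities on $\T$.

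Our first result covers every non-integrable power $\sigma>1$.

\begin{theorem}\label{thm:D}
Let $\sigma>1$, $s>1$ and $A\in\C$. For all $\delta,K>0$ there exist a trigonometric polynomial $\varphi$ and a time $T>0$ such that the solution of \eqref{gdnls} is global and smooth, and
\[
\|\varphi-A\|_{H^s}<\delta,\qquad
\sup_{t\in\R}\|\pt_xu(t)\|_{L^2}<\delta,\qquad
\|u(T)\|_{H^s}>K .
\]
\end{theorem}

With $A=0$ the statement is false for $s=1$, by the conservation laws. It is also false for $\sigma=1$ and $s=2$. The theorem shows that the remainder in the $H^2$ identity of \cite{HOV} cannot be removed by any choice of correction terms.

\begin{corollary}\label{cor}
Let $\sigma>1$. On no ball about the origin of $H^2(\T)$ is there a functional that is conserved by \eqref{gdnls} and comparable to $\|u\|_{H^2}^2$.
\end{corollary}

Indeed, such a functional would keep small solutions inside the ball. Our construction also applies to the equation
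\begin{equation}\label{nls}
i\pt_tu+\pt_x^2u=\pm|u|^{2p}u,\qquad(t,x)\in\R\times\T .
\end{equation}

\begin{theorem}\label{thm:P}
Let $p\ge2$ be an integer and $s>p+1$. For either sign and all $\delta,K>0$ there exist a global smooth solution of \eqref{nls} and a time $T>0$ such that
\[
\|u(0)\|_{H^s}<\delta,\qquad\|u(T)\|_{H^s}>K .
\]
\end{theorem}

As in \cite{CKSTT}, we find a growing solution of the resonant system and transfer it to the equation by averaging. The obstacle in one dimension is the resonant system itself. Its cubic gauge-invariant part exchanges no energy. Its higher-order parts do, but they are dominated by nonlinear frequency shifts once many modes are excited. We therefore do not try to move the bulk of the solution. We let a weak wave, the \emph{carrier}, hop along frequencies $k_j\sim(1+\theta)^j$, where $\theta$ is small. Each hop is made resonant by its own \emph{pump} modes, whose frequencies are only of size $\sqrt\theta\,k_j$ or less. About $\theta^{-1}$ hops are needed, so the pumps contribute about $\theta^{s-1}$ to the square of the $H^s$ norm. Their amplitudes are chosen so that their frequency shifts cancel in every hop. For \eqref{gdnls} the resonances come from the expansion about a nonzero constant, where three waves merge into one with a coefficient proportional to $\sigma(\sigma-1)$.

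Driving a wave through successive resonances by a prescribed potential is familiar from the linear theory \cite{B99}. Here the potential must be generated by the solution, and it is depleted as the carrier passes. To reach every $s>1$ the depletion cannot be treated as a perturbation that vanishes with $\theta$. We absorb it into a solution-dependent phase, in the spirit of Grenier's approach to the semiclassical limit \cite{G}.

Section \ref{sec:chain} introduces the resonant systems and reduces them to ordinary differential equations on chains of frequencies. Section \ref{sec:transfer}, the core of the paper, constructs the growing solutions. Section \ref{sec:proof} proves the two theorems and discusses their limits. Section \ref{sec:heur} explains the choices made in Section \ref{sec:transfer}. A genericity lemma is proved in Appendix \ref{sec:app}.

\subsection*{Notation}
We write $\pt=\pt_x$ and $\int f=\frac1{2\pi}\int_0^{2\pi}f\,dx$, and we use this measure for $L^r$ norms and for the inner product $(f,g)=\int f\bar g$. The Fourier coefficients of $f$ are $f_n$, and
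\[
\|f\|_{\dot H^s}^2=\sum_{n\ne0}|n|^{2s}|f_n|^2,\qquad
\|f\|_{H^s}^2=|f_0|^2+\|f\|_{\dot H^s}^2,\qquad \Pi f=f-f_0 .
\]
The group $S(t)=e^{it\pt^2}$ is $2\pi$-periodic. We refer to \eqref{gdnls} as case (D) and to \eqref{nls} as case (P). In case (P) we take the plus sign until Section \ref{sec:proofs}. We always assume $s>1$ in case (D) and $s>p+1$ in case (P).

\section{Resonant systems on chains}\label{sec:chain}

\subsection{The resonant systems}
In case (D) let $X=\Pi H^1$ and $\mu=\sigma(\sigma-1)>0$. For $V\in X$ set
\begin{equation}\label{QN}
\begin{gathered}
P(V)=\sum n|V_n|^2,\qquad
B(V)=\sigma^2|V|^2+\frac\mu2(V^2+\bar V^2)-\sigma\|V\|_{L^2}^2,\\
\cQ(V)=-\sigma\Pi\big((V+\bar V)\pt V\big),\qquad
\cN(V)=-\Pi\big(B(V)\pt V\big)+i\sigma P(V)V .
\end{gathered}
\end{equation}
We will see in Section \ref{sec:proofs} that $\cQ$ and $\cN$ are the quadratic and cubic parts of \eqref{gdnls} near a constant. In case (P) let $X=H^1$, $\cQ=0$ and $\cN(V)=-i|V|^{2p}V$. In both cases the \emph{resonant system} is
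\begin{equation}\label{res}
\frac{dV}{dt}=\cR(V),\qquad
\cR(V)=\frac1{2\pi}\int_0^{2\pi}S(-\tau)\cN(S(\tau)V)\,d\tau .
\end{equation}
Sections \ref{sec:chain} and \ref{sec:transfer} are devoted to the following result.

\begin{theorem}\label{thm:res}
For every $K_1>0$ there exist a finite set $\Lambda\subset\Z\setminus\{0\}$, a global solution $\tilde V$ of \eqref{res} with frequencies in $\Lambda$, and $T_*>0$ such that
\[
\|\tilde V(T_*)\|_{\dot H^s}>K_1\|\tilde V(0)\|_{\dot H^s}>0 .
\]
\end{theorem}

\subsection{Chains}
In case (D) let $q=2$ and $\iota_1=\iota_2=1$. In case (P) let $q=2p$, with $\iota_l=1$ for $l\le p$ and $\iota_l=-1$ for $l>p$.

\begin{definition}\label{def:chain}
A \emph{chain} of length $L$ is a labeled family $\Lambda$ of distinct nonzero real numbers, the carriers $k_0,\dots,k_L$ and the pumps $\pi_{j,l}$ $(0\le j<L$, $1\le l\le q)$, such that
\begin{equation}\label{link}
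k_{j+1}=k_j+\sum_l\iota_l\pi_{j,l},\qquad
k_{j+1}^2=k_j^2+\sum_l\iota_l\pi_{j,l}^2\qquad(0\le j<L).
\end{equation}
Let $e_n$, $n\in\Lambda$, be the standard basis of $\Z^\Lambda$, and put
\[
r^j=e_{k_j}-e_{k_{j+1}}+\sum_l\iota_le_{\pi_{j,l}} .
\]
The support of $r^j$, which has $q+2$ points, is the $j$th \emph{link}. The chain is \emph{nondegenerate} if the following holds. Whenever $0\ne\lambda\in\Z^\Lambda$ satisfies $\sum|\lambda_n|\le q+1$ and the number $n_*=\sum\lambda_nn$ satisfies $n_*^2=\sum\lambda_nn^2$, we have $n_*\in\Lambda$, and $\lambda-e_{n_*}$ is $0$ or one of the vectors $\pm r^j$.
\end{definition}

The next lemma is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:dense}
Every chain is a limit of nondegenerate chains of rational numbers.
\end{lemma}

Given a chain and $v\in\C^\Lambda$, we write
\[
w_j=v_{k_j},\qquad
b_j=\prod_{\iota_l=1}v_{\pi_{j,l}}\prod_{\iota_l=-1}\bar v_{\pi_{j,l}},\qquad
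Y_j=b_jw_j\bar w_{j+1}.
\]
The \emph{chain system} is
\begin{equation}\label{cs}
i\dot v_n=\omega_nv_n+\frac{\pt}{\pt\bar v_n}\sum_{j=0}^{L-1}\kappa_j(Y_j+\bar Y_j),\qquad n\in\Lambda,
\end{equation}
where in case (D)
\begin{equation}\label{omD}
\kappa_j=\mu k_{j+1},\qquad
\omega_n=\mu\sum_{m\in\Lambda}(n+m)|v_m|^2-\sigma^2n|v_n|^2,
\end{equation}
and in case (P), with multi-indices $\nu$ on $\Lambda$ and multinomial coefficients,
\begin{equation}\label{omP}
\kappa_j=\kappa:=p!\,(p+1)!,\qquad
\omega_n=\sum_{|\nu|=p}\binom p\nu\binom{p+1}{\nu+e_n}\prod_m|v_m|^{2\nu_m}.
\end{equation}

\begin{lemma}\label{lem:red}
Let $\Lambda\subset\Z$ be a nondegenerate chain. If $v$ solves \eqref{cs}, then $\sum_{n\in\Lambda}v_ne^{inx}$ solves \eqref{res}.
\end{lemma}

\begin{proof}
Let $V=\sum v_ne^{inx}$ and expand a product of $q+1$ factors $V$, $\pt V$ or $\bar V$. Attach to each monomial the vector $\lambda$ which counts the factors $v_n$ positively and the factors $\bar v_n$ negatively. It is nonzero because $q+1$ is odd. The monomial has frequency $n_*=\sum\lambda_nn$, and it survives the average in \eqref{res} exactly when $n_*^2=\sum\lambda_nn^2$. By nondegeneracy, only the monomials with $n_*\in\Lambda$ and $\lambda=e_{n_*}$ or $\lambda=e_{n_*}\pm r^j$ survive.

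In case (P), those of the first kind add up to $\omega_{n_*}v_{n_*}$. Each one of the second kind consists of $q+1$ distinct modes of a link and occurs $p!\,(p+1)!$ times. This gives \eqref{cs}.

In case (D) we have $i\cN(V)=\Pi(B(V)(-i\pt V))-\sigma P(V)V$, and the entries of $r^j$ add up to $2$. Hence $|V|^2(-i\pt V)$ produces only monomials of the first kind. At frequency $n$ they add up to
\[
\big(n\|V\|_{L^2}^2+P(V)-n|v_n|^2\big)v_n .
\]
Multiplying by $\sigma^2$ and subtracting $\sigma(n\|V\|_{L^2}^2+P(V))v_n$, we obtain $\omega_nv_n$. The term $\frac\mu2V^2(-i\pt V)$ produces $b_jw_j$ at frequency $k_{j+1}$, with coefficient $\mu(k_j+\pi_{j,1}+\pi_{j,2})=\kappa_j$. The term $\frac\mu2\bar V^2(-i\pt V)$ produces $\kappa_j\pt\bar Y_j/\pt\bar v_n$ at the other three frequencies $n$ of the link.
\end{proof}

\subsection{Basic identities}
Put $I_j=|w_j|^2$, and let $F_j=\sum_{l>j}I_l$ be the carrier mass beyond the $j$th link. We set $w_{-1}=w_{L+1}=0$.

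\begin{lemma}\label{lem:id}
Solutions of \eqref{cs} are global. The carrier mass $\varrho=\sum I_j$ is constant, and there are constants $\alpha_{j,l}$ such that $|v_{\pi_{j,l}}|^2=\alpha_{j,l}-\iota_lF_j$. With
\[
G_j(F)=\prod_l(\alpha_{j,l}-\iota_lF),\qquad\Omega_j=\sum_l\iota_l\omega_{\pi_{j,l}},
\]
we have $|b_j|^2=G_j(F_j)$ and
\begin{align}
i\dot w_j&=\kappa_{j-1}b_{j-1}w_{j-1}+\kappa_j\bar b_jw_{j+1}+\omega_{k_j}w_j,\label{w}\\
i\dot b_j&=-\kappa_jG_j'(F_j)\bar w_jw_{j+1}+\Omega_jb_j,\label{b}\\
\dot F_j&=2\kappa_j\Im Y_j .\label{F}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{w} is \eqref{cs} for $n=k_j$. It gives $\dot I_j=2\kappa_{j-1}\Im Y_{j-1}-2\kappa_j\Im Y_j$, with $Y_{-1}=Y_L=0$. This proves \eqref{F} and the conservation of $\varrho$. For a pump, \eqref{cs} gives $\frac d{dt}|v_{\pi_{j,l}}|^2=-2\iota_l\kappa_j\Im Y_j$. Hence all modes stay bounded. Finally, the $l$th pump contributes
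\[
\iota_l\kappa_j\Big(\prod_{l'\ne l}|v_{\pi_{j,l'}}|^2\Big)\bar w_jw_{j+1}+\iota_l\omega_{\pi_{j,l}}b_j
\]
to $i\dot b_j$. The sum over $l$ is \eqref{b}.
\end{proof}

\section{Energy transfer along a chain}\label{sec:transfer}

\subsection{The geometric chain}
Fix $R\ge10$. In this section constants may depend on $R$, $s$ and $\sigma$ or $p$, but not on the small parameters $\varrho$ and $\theta$. Let
\[
k_j=\tfrac13(1+\theta)^j,\qquad\pi_{j,l}=\gamma_lk_j,
\]
and let $L$ be the least integer with $k_L\ge R$. Then $L\le C/\theta$ and $k_L\le2R$. For $3\le l\le q$ we take $\gamma_l=\theta(12R)^{-l}$. We determine $\gamma_1>\gamma_2$ by
\[
\sum_l\iota_l\gamma_l=\theta,\qquad\sum_l\iota_l\gamma_l^2=2\theta+\theta^2,
\]
so that \eqref{link} holds and $\gamma_1=\sqrt\theta+O(\theta)$, $\gamma_2=-\sqrt\theta+O(\theta)$. For small $\theta$ the families $(k_j)_j$ and $(\gamma_lk_j)_j$, $1\le l\le q$, lie in disjoint intervals. We thus have a chain, and
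\begin{equation}\label{cheap}
\sum_{j,l}|\pi_{j,l}|^{2s}\le C\theta^{s-1}.
\end{equation}
We write $\|v\|_s^2=\sum_{n\in\Lambda}|n|^{2s}|v_n|^2$.

\begin{proposition}\label{prop:transfer}
If $\theta$ is small enough, there exist $\varrho,T>0$ and a solution of \eqref{cs} on the geometric chain such that
\[
0<\|v(0)\|_s^2\le(4^s+1)\varrho,\qquad\|v(T)\|_s^2\ge(R/6)^s\varrho .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Choose $R$ with $(R/6)^s>(4^s+1)K_1^2$. The solution of Proposition \ref{prop:transfer} satisfies $\|v(T)\|_s>K_1\|v(0)\|_s$. Keep its initial amplitudes fixed and vary the chain. The solution of \eqref{cs} varies continuously, so by Lemma \ref{lem:dense} the inequality holds on some nondegenerate rational chain. Now multiply all frequencies by a common denominator. This preserves nondegeneracy and the ratio of the two norms. It multiplies the right side of \eqref{cs} by a positive constant in case (D), and leaves it unchanged in case (P). Lemma \ref{lem:red} completes the proof.
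\end{proof}

It remains to prove Proposition \ref{prop:transfer}. We begin with the simpler case.

\subsection{The power case}
We use the couplings of the perfect state transfer chain \cite{CDEL}. Let $\varrho\le1$ and
\[
w_0(0)=\sqrt\varrho,\qquad w_j(0)=0\ \ (j\ge1),\qquad
v_{\pi_{j,l}}(0)=\sqrt{\alpha_j},
\]
where $\alpha_j^{2p}=(j+1)(L-j)/L^2\le1$. Then $G_j(F)=(\alpha_j^2-F^2)^p$, so $G_j(F_j)=\alpha_j^{2p}+O(\varrho)$ and $G_j'(F_j)=O(1)$.

By \eqref{omP}, $\omega_n-\omega_m$ is a homogeneous polynomial of degree $p$ in the squared moduli of the modes. Its coefficients are bounded in terms of $p$, and it vanishes when $|v_n|=|v_m|$. The squared moduli add up to $O(L)$, so
\[
|\omega_n-\omega_m|\le CL^{p-1}\big||v_n|^2-|v_m|^2\big| .
\]
Pair each pump having $\iota_l=1$ with one having $\iota_l=-1$ in the same link, and pair $k_j$ with $k_{j+1}$. In each pair the squared moduli differ by at most $2\varrho$. Therefore
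\begin{equation}\label{detP}
|\Omega_j+\omega_{k_j}-\omega_{k_{j+1}}|\le CL^{p-1}\varrho .
\end{equation}
From \eqref{w} and \eqref{b},
\begin{align*}
i\dot Y_j={}&\kappa G_j(F_j)(I_{j+1}-I_j)
+\kappa\big(b_{j-1}b_jw_{j-1}\bar w_{j+1}-b_jb_{j+1}w_j\bar w_{j+2}\big)\\
&-\kappa G_j'(F_j)I_jI_{j+1}+(\Omega_j+\omega_{k_j}-\omega_{k_{j+1}})Y_j .
\end{align*}
When we sum over $j$, the second term telescopes to zero. The last two contribute $O(L^{p-1}\varrho^2)$ by \eqref{detP}.

Let $J=\sum jI_j=\sum_{j=0}^{L-1}F_j$. By \eqref{F} we have $\dot J=2\kappa\Im\sum Y_j$. Moreover $\alpha_j^{2p}-\alpha_{j-1}^{2p}=(L-2j)/L^2$ for $0\le j\le L$, with $\alpha_{-1}=\alpha_L=0$. Summation by parts gives
\[
\ddot J=\frac{2\kappa^2}{L^2}(L\varrho-2J)+O(L^{p-1}\varrho^2),\qquad J(0)=\dot J(0)=0 .
\]
At $T=\pi L/(2\kappa)$ we therefore have $J(T)=L\varrho+O(L^{p+1}\varrho^2)$. Take $\varrho=c_0L^{-p}$ with a small constant $c_0$, so that $J(T)\ge L\varrho/2$. By Jensen's inequality,
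\[
\|v(T)\|_s^2\ge\varrho\,k_0^{2s}(1+\theta)^{2sJ(T)/\varrho}\ge\varrho\,(k_0k_L)^s\ge\varrho\,(R/3)^s .
\]
On the other hand $\|v(0)\|_s^2\le\varrho+C\theta^{s-1}$ by \eqref{cheap}. Since $\varrho\ge c\,\theta^p$ and $s-1>p$, this is at most $2\varrho$ for small $\theta$. \qed

\subsection{The derivative case}\label{sec:Dcase}
We now choose $\varrho$ small, and then $\theta$ small depending on $\varrho$. It is essential that $\varrho$ does not depend on $\theta$. Put
\[
y_j=1/k_j,\qquad T=\frac{1-4/R}{2\mu\theta},
\]
and note that $y_j-y_{j+1}=\theta/k_{j+1}$.

\medskip\noindent\emph{Step 1: The initial data.}
Define $\beta=O(\varrho)$ and $\xi=O(\sqrt\theta)$ by
\[
\beta=-\frac{k_0\varrho}{k_L-k_0},\qquad\gamma_1(1+\xi)+\gamma_2(1-\xi)=\theta\beta .
\]
We shall have $\alpha_{j,1}=1+\xi$ and $\alpha_{j,2}=1-\xi$ for every $j$, so that $G_j(F)=G(F):=(1-F)^2-\xi^2$. For $0\le F\le\varrho$ define $\Gamma(F)\in\C$ by
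\begin{equation}\label{Gamma}
|\Gamma(F)|^2=G(F),\qquad\Re\Gamma(F)=\frac{\sigma^2}{2\mu}(F-\beta),\qquad\Im\Gamma(F)<0 .
\end{equation}
Then $|\Gamma|\le1$, $\Gamma=-i+O(\varrho+\theta)$ and $|\Gamma'|+|\Gamma''|\le C$.

Fix a smooth function $\chi\ge0$, not identically zero, supported in $\{|y-1|\le1/R\}$. Let $w_j(0)$ be the positive multiple of $\chi(y_j)$ for which $\sum I_j=\varrho$. The multiple is of size $\sqrt{\varrho\theta}$, so
\begin{equation}\label{data}
\max_jI_j(0)\le C\varrho\theta,\qquad\sum_j|w_{j+1}(0)-w_j(0)|^2\le C\varrho\theta^2 .
\end{equation}
Give the pumps the squared moduli $\alpha_{j,l}-F_j(0)$, and phases such that $\bar b_j(0)=\Gamma(F_j(0))$. By \eqref{cheap},
\[
\|v(0)\|_s^2\le4^s\varrho+C\theta^{s-1}\le(4^s+1)\varrho .
\]

By Lemma \ref{lem:id}, at all times
\[
\sum_l\pi_{j,l}|v_{\pi_{j,l}}|^2=\theta k_j(\beta-F_j)=(k_{j+1}-k_j)(\beta-F_j).
\]
Since $\sum_j(k_{j+1}-k_j)F_j=\sum_j(k_j-k_0)I_j$, it follows that
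\[
\sum_{n\in\Lambda}n|v_n|^2=\beta(k_L-k_0)+k_0\varrho=0 .
\]
Using \eqref{omD}, \eqref{link} and \eqref{Gamma}, we obtain
\begin{equation}\label{detD}
\omega_{k_{j+1}}-\omega_{k_j}-\Omega_j
=-2\mu\theta k_j\Re\Gamma(F_j)-\sigma^2(k_{j+1}I_{j+1}-k_jI_j).
\end{equation}

\medskip\noindent\emph{Step 2: The ends of the chain are not reached.}
Let $\zeta_j=\exp(\theta^{-1/2}|y_j-1|)$. We have
\[
|\zeta_{j+1}-\zeta_j|\le\frac{\sqrt\theta+C\theta}{k_{j+1}}\min(\zeta_j,\zeta_{j+1}),
\qquad|\dot F_j|\le\mu k_{j+1}(I_j+I_{j+1}),
\]
the latter by \eqref{F} and $|b_j|\le1$. Hence
\[
\frac d{dt}\sum\zeta_jI_j=\sum(\zeta_{j+1}-\zeta_j)\dot F_j\le(2\mu\sqrt\theta+C\theta)\sum\zeta_jI_j .
\]
The sum is initially at most $\varrho\exp(\theta^{-1/2}/R)$. On $[0,T]$ it is therefore at most $C\varrho\exp(\theta^{-1/2}(1-3/R))$. Both $|y_0-1|$ and $|y_L-1|$ are at least $1-1/R$, so for small $\theta$
\begin{equation}\label{ends}
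I_0+I_L\le\varrho\theta^4\qquad\text{on }[0,T].
\end{equation}

\medskip\noindent\emph{Step 3: A change of phase.}
Define continuous real functions $\phi_j(t)$ by $\phi_0=0$, $\phi_j(0)=0$ and
\[
\bar b_je^{i(\phi_{j+1}-\phi_j)}=\Gamma(F_j).
\]
This is possible because the two sides have the same nonzero modulus. Set
\[
W_j=e^{-i\phi_j}w_j,\qquad g_j=\kappa_j\Gamma(F_j),\qquad\Phi_j=\omega_{k_j}+\dot\phi_j\in\R .
\]
We define $g_{-1}$ and $g_L$ by the same formula, with $F_{-1}=\varrho$, $F_L=0$ and $k_{L+1}=(1+\theta)k_L$. We also set $W_{-1}=W_{L+1}=0$. Then $\bar Y_j=\Gamma(F_j)\bar W_jW_{j+1}$, and \eqref{w} becomes
\begin{equation}\label{W}
i\dot W_j=\bar g_{j-1}W_{j-1}+g_jW_{j+1}+\Phi_jW_j,\qquad0\le j\le L .
\end{equation}
By \eqref{b}, \eqref{F} and the identity $G'/G=2\Re(\Gamma'/\Gamma)$,
\begin{align*}
\frac d{dt}\arg b_j&=2\kappa_j\Re(\Gamma'/\Gamma)\Re\bar Y_j-\Omega_j,\\
\frac d{dt}\arg\Gamma(F_j)&=-2\kappa_j\Im(\Gamma'/\Gamma)\Im\bar Y_j .
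\end{align*}
Here and below $\Gamma$ and $\Gamma'$ are evaluated at $F_j$. The sum of these two expressions is $\dot\phi_{j+1}-\dot\phi_j$. Combining this with \eqref{detD}, we get
\begin{equation}\label{dPhi}
\Phi_{j+1}-\Phi_j=2\kappa_j\Re(\Gamma'\bar W_jW_{j+1})-2\mu\theta k_j\Re\Gamma-\sigma^2(k_{j+1}I_{j+1}-k_jI_j).
\end{equation}

\medskip\noindent\emph{Step 4: The carrier stays spread out.}
Let $Z_j=W_{j+1}-W_j$ and $\|Z\|^2=\sum_{j=0}^{L-1}|Z_j|^2$. We claim that
\begin{equation}\label{Z}
\|Z\|^2\le C\varrho\theta^2\qquad\text{on }[0,T].
\end{equation}
Taking differences in \eqref{W}, we find for $0\le j<L$
\begin{equation}\label{Zeq}
\begin{aligned}
i\dot Z_j={}&\bar g_{j-1}Z_{j-1}+g_jZ_{j+1}+\Phi_{j+1}Z_j\\
&+(g_{j+1}-g_j)(Z_j+Z_{j+1})+D_jW_j,
\end{aligned}
\end{equation}
where
\[
D_j=(g_{j+1}-g_j)+(\bar g_j-\bar g_{j-1})+\Phi_{j+1}-\Phi_j .
\]
Consider an interval $[0,T']\subset[0,T]$ on which $\max_jI_j\le\theta$. Since $F_{j+1}=F_j-I_{j+1}$, $F_{j-1}=F_j+I_j$ and $\kappa_{j+1}=(1+\theta)\kappa_j$, Taylor's formula gives
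\begin{align*}
g_{j+1}-g_j&=\theta\kappa_j\Gamma-\kappa_j\Gamma'I_{j+1}+O(\theta^2),\\
g_j-g_{j-1}&=\theta\kappa_j\Gamma-\kappa_j\Gamma'I_j+O(\theta^2).
\end{align*}
In particular $|g_{j+1}-g_j|\le C\theta$. Both $I_{j+1}$ and $\bar W_jW_{j+1}$ equal $I_j+O(\sqrt\theta|Z_j|)$. Hence, modulo $O(\theta^2+\sqrt\theta|Z_j|)$,
\begin{align*}
(g_{j+1}-g_j)+(\bar g_j-\bar g_{j-1})&\equiv2\theta\kappa_j\Re\Gamma-2\kappa_jI_j\Re\Gamma',\\
\Phi_{j+1}-\Phi_j&\equiv2\kappa_jI_j\Re\Gamma'-2\theta\kappa_j\Re\Gamma,
\end{align*}
where the second line follows from \eqref{dPhi}. The main terms cancel, and we are left with
\[
|D_jW_j|\le C\big(\theta^2|W_j|+\theta|Z_j|\big).
\]

The first three terms on the right of \eqref{Zeq} form a Hermitian operator. They contribute to $\frac d{dt}\|Z\|^2$ only through the boundary values $Z_{-1}=W_0$ and $Z_L=-W_L$. By \eqref{ends},
\[
\frac d{dt}\|Z\|^2\le C\|Z\|\big(\theta\|Z\|+\theta^2\sqrt\varrho\big)\le C\theta\|Z\|^2+C\varrho\theta^3 .
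\]
As $T\le C/\theta$, Gronwall's lemma and \eqref{data} give \eqref{Z} on $[0,T']$. It follows that on $[0,T']$
\[
\max_jI_j\le I_0+2\sqrt\varrho\,\|Z\|\le C\varrho\theta .
\]
The constant does not depend on $\varrho$, $\theta$ or $T'$. We fix $\varrho$ so small that the right side is at most $\theta/2$. By continuity we may take $T'=T$, which proves \eqref{Z}.

\medskip\noindent\emph{Step 5: Transport.}
By \eqref{F}, \eqref{ends}, \eqref{Z} and $\Gamma=-i+O(\varrho+\theta)$,
\begin{align*}
\frac d{dt}\sum y_jI_j=-\sum_{j<L}\frac{\theta}{k_{j+1}}\dot F_j
&=2\mu\theta\sum_{j<L}\Im\big(\Gamma(F_j)\bar W_jW_{j+1}\big)\\
&=-2\mu\theta\varrho\,\big(1+O(\varrho+\theta)\big).
\end{align*}
We may assume that the term $O(\varrho+\theta)$ is at most $1/R$ in absolute value. Then
\[
\frac1\varrho\sum y_jI_j(T)\le\Big(1+\frac1R\Big)-\Big(1-\frac4R\Big)+\frac1R=\frac6R .
\]
Jensen's inequality for $y\mapsto y^{-2s}$ yields $\|v(T)\|_s^2\ge\varrho\,(R/6)^{2s}$. This completes the proof of Proposition \ref{prop:transfer}. \qed

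\section{Growth of Sobolev norms}\label{sec:proof}

\subsection{Convergence to the resonant system}
We compare the equation with its resonant system in $L^2$. Only an $H^1$ bound for the true solution is needed, and the conservation laws will supply it.

\begin{lemma}\label{lem:maps}
Let $M>0$, and let $V,V'\in X$ have $H^1$ norms at most $M$. Then, with $C=C(M)$,
\begin{gather}
\|\cQ(V)\|_{L^2}+\|\cN(V)\|_{L^2}\le C,\label{m1}\\
\|\cQ(V)-\cQ(V')\|_{H^{-1}}+\|\cN(V)-\cN(V')\|_{H^{-1}}\le C\|V-V'\|_{L^2},\label{m2}\\
\int_0^{2\pi}S(-\tau)\cQ(S(\tau)V)\,d\tau=0 .\label{m3}
\end{gather}
If in addition $\|V'\|_{H^2}\le M$, then
\begin{equation}\label{m4}
\Re\big(\cR(V)-\cR(V'),V-V'\big)\le C\|V-V'\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
In case (P) all of this follows from $H^1\subset L^\infty$. Consider case (D). The same embedding gives \eqref{m1}. The estimate \eqref{m2} follows from
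\begin{gather*}
\|fg\|_{H^{-1}}\le C\|f\|_{L^2}\|g\|_{L^2},\qquad
\|f\pt g\|_{H^{-1}}\le C\|f\|_{H^1}\|g\|_{L^2},\\
|P(V)-P(V')|\le2M\|V-V'\|_{L^2}.
\end{gather*}
The monomials $V_mV_n$ and $\bar V_mV_n$ in \eqref{m3} oscillate in $\tau$ with frequencies $2mn$ and $2m(m-n)$. These are nonzero, since $V$ has mean zero and $\Pi$ removes the terms $\bar V_nV_n$. This proves \eqref{m3}.

For \eqref{m4} let $f=S(\tau)V$, $f'=S(\tau)V'$ and $d=f-f'$. Since $B(f)$ is real and $d$ has mean zero,
\begin{align*}
\Re(\cN(f)-\cN(f'),d)={}&\frac12\int\pt B(f)\,|d|^2-\Re\int(B(f)-B(f'))\,\pt f'\,\bar d\\
&+\sigma\big(P(f)-P(f')\big)\Re(if',d).
\end{align*}
The right side is at most $C\|d\|_{L^4}^2$, because $\pt B(f)$ is bounded in $L^2$ and $\pt f'$ in $L^\infty$. We average in $\tau$ and apply Zygmund's inequality \cite{Z}
\[
\frac1{2\pi}\int_0^{2\pi}\|S(\tau)g\|_{L^4}^4\,d\tau\le2\|g\|_{L^2}^4
\]
to $g=V-V'$.
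\end{proof}

\begin{proposition}\label{prop:avg}
Let $\tilde V$ and $T_*$ be as in Theorem \ref{thm:res}, and let $M>0$ and $0<\eta,\eps\le1$. Suppose that $V\in C([0,\infty),X\cap H^2)\cap C^1([0,\infty),L^2)$ satisfies $V(0)=\tilde V(0)$ and, for all $t\ge0$,
\begin{gather}
\|V\|_{H^1}\le M,\notag\\
\big\|\pt_tV-i\pt^2V-\eta\eps\cQ(V)-\eta\eps^2\cN(V)\big\|_{L^2}\le M\eta^2\eps^2 .\label{hyp}
\end{gather}
Put $h=2\pi\eta\eps^2$. Then for all integers $m$ with $0\le mh\le T_*$,
\[
\|V(2\pi m)-\tilde V(mh)\|_{L^2}^2\le C\eta,
\]
where $C$ is independent of $\eta$ and $\eps$.
\end{proposition}

\begin{proof}
Write $V^m=V(2\pi m)$. Duhamel's formula and \eqref{m1} give
\begin{equation}\label{period}
\|V(2\pi m+\tau)-S(\tau)V^m\|_{L^2}\le C\eta\eps\qquad(0\le\tau\le2\pi).
\end{equation}
Apply Duhamel's formula over a full period, and replace $V(2\pi m+\tau)$ by $S(\tau)V^m$ in the nonlinear terms. By \eqref{m2} and \eqref{period}, this changes the result by $O(\eta^2\eps^2)$ in $H^{-1}$. In view of \eqref{m3} and \eqref{hyp},
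\[
\|V^{m+1}-V^m-h\cR(V^m)\|_{H^{-1}}\le Ch\eta .
\]
The same estimate holds with $\tilde V(mh)$ in place of $V^m$, by Taylor's formula.

The difference $d^m=V^m-\tilde V(mh)$ is bounded in $H^1$. By \eqref{period} it also satisfies $\|d^{m+1}-d^m\|_{L^2}^2\le C\eta^2\eps^2\le Ch\eta$. Hence \eqref{m4} gives
\begin{align*}
\|d^{m+1}\|_{L^2}^2&=\|d^m\|_{L^2}^2+2\Re(d^{m+1}-d^m,d^m)+\|d^{m+1}-d^m\|_{L^2}^2\\
&\le(1+Ch)\|d^m\|_{L^2}^2+Ch\eta .
\end{align*}
Since $d^0=0$, the proposition follows by iteration.
\end{proof}

Let $t_*=2\pi\lfloor T_*/h\rfloor$. As $\eta\to0$ with $M$ fixed, $V(t_*)$ converges to $\tilde V(T_*)$ in $L^2$. The limit has finitely many frequencies, so for small $\eta$
\begin{equation}\label{grow}
\|V(t_*)\|_{\dot H^s}>K_1\|\tilde V(0)\|_{\dot H^s}.
\end{equation}

\subsection{Proof of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The case $A=0$ follows from the case of a small nonzero constant. By phase invariance we may thus assume $A>0$. Take $\tilde V$ from Theorem \ref{thm:res} with $K_1=2K/\delta$. For a large integer $N$ set
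\[
\eta=\frac{A^{2\sigma}}N,\qquad\eps=\frac{\delta}{2AN^s\|\tilde V(0)\|_{\dot H^s}} .
\]
Since $s>1$, we have $\eps\le\eta\le1$ for large $N$. All constants below are independent of $N$. Let $U$ be the maximal $H^2$ solution of
\[
\pt_tU=i\pt^2U-\eta|U|^{2\sigma}\pt U,\qquad
U(0)=\big(1-\eps^2\|\tilde V(0)\|_{L^2}^2\big)^{1/2}+\eps\tilde V(0).
\]
Theorem A applies, since $\eta^{1/(2\sigma)}U$ solves \eqref{gdnls}. The function $u(t,x)=AU(N^2t,Nx)$ also solves \eqref{gdnls}. Its initial value $\varphi$ is a trigonometric polynomial with $\|\varphi-A\|_{H^s}\le\delta/2+C\eps^2<\delta$.

We have $\|U(t)\|_{L^2}=1$, and the quantity
\[
\|\pt U\|_{L^2}^2+\frac\eta{\sigma+1}\Im\int\Pi\big(|U|^{2\sigma}\bar U\big)\,\pt U
\]
is conserved. As long as $\|\pt U\|_{L^2}\le1$, Poincar\'e's inequality bounds the second term by $C\eta\|\pt U\|_{L^2}^2$. By continuity, for large $N$,
\begin{equation}\label{H1}
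\|\pt U(t)\|_{L^2}\le2\|\pt U(0)\|_{L^2}\le C\eps
\end{equation}
on the whole interval of existence. So $U$ is global, and $\|\pt u(t)\|_{L^2}\le CN^{1-s}<\delta$.

By \eqref{H1} the mean of $U$ has modulus $1+O(\eps^2)$. We can therefore write
\[
U(t,x+\eta t)=e^{i\vartheta(t)}\big(\alpha(t)+\eps V(t,x)\big),\qquad
\alpha=\big(1-\eps^2\|V\|_{L^2}^2\big)^{1/2},
\]
where $\vartheta$ is real and $C^1$, $\vartheta(0)=0$, and $V$ is bounded in $X$ with $V(0)=\tilde V(0)$. Put $a=|\alpha+\eps V|^{2\sigma}-1$. Separating the mean in the equation, we obtain
\[
\pt_tV=i\pt^2V-\eta\Pi(a\,\pt V)-i\dot\vartheta V,\qquad
\dot\vartheta=-\frac{\eta\eps}\alpha\Im\int a\,\pt V .
\]
The expansion of $(1+z)^\sigma(1+\bar z)^\sigma$ at $z=\alpha-1+\eps V$ gives, uniformly in $(t,x)$,
\[
a=\eps\sigma(V+\bar V)+\eps^2B(V)+O(\eps^3).
\]
Consequently $\dot\vartheta=-\eta\eps^2\sigma P(V)+O(\eta\eps^3)$. By \eqref{QN}, the left side of \eqref{hyp} is $O(\eta\eps^3)$, so \eqref{hyp} holds because $\eps\le\eta$. For large $N$ and $T=t_*/N^2$, \eqref{grow} now gives
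\[
\|u(T)\|_{H^s}\ge A\eps N^s\|V(t_*)\|_{\dot H^s}>K_1\delta/2=K .
\]

It remains to check smoothness. By \eqref{H1}, $|u|$ stays in $[A/2,2A]$, where $|u|^{2\sigma}$ is a smooth real function of $u$. The standard energy method then yields a local smooth solution obeying $\frac d{dt}\|u\|_{H^m}^2\le C_m\|\pt u\|_{L^\infty}\|u\|_{H^m}^2$ for every $m$. It coincides with $u$ by uniqueness. Since $u\in C(\R,H^2)$, the norm $\|\pt u\|_{L^\infty}$ is locally bounded in time, and smoothness persists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
Conjugating the amplitudes $v_n$ reverses the sign of the right side of \eqref{cs}. Hence Theorem \ref{thm:res} and Proposition \ref{prop:avg} hold for both signs in \eqref{nls}. Take $K_1=2K/\delta$ and $\eps=1$, and for a large integer $N$ set
\[
A=\frac{\delta}{2N^s\|\tilde V(0)\|_{\dot H^s}},\qquad\eta=\frac{A^{2p}}{N^2}.
\]
Let $V$ solve $i\pt_tV+\pt^2V=\pm\eta|V|^{2p}V$ with $V(0)=\tilde V(0)$. The $L^2$ norm and the quantity $\|\pt V\|_{L^2}^2\pm\frac\eta{p+1}\int|V|^{2p+2}$ are conserved. By continuity, $\|V(t)\|_{H^1}^2\le\|\tilde V(0)\|_{H^1}^2+1$ when $\eta$ is small. Thus $V$ is global and smooth, and \eqref{hyp} holds with vanishing left side. The function $u(t,x)=AV(N^2t,Nx)$ solves \eqref{nls} and has $\|u(0)\|_{H^s}=\delta/2$. By \eqref{grow}, $\|u(t_*/N^2)\|_{H^s}>K$ for large $N$.
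\end{proof}

\subsection{Comments on our proof}
As in \cite{CKSTT}, the solution depends on $K$. We do not construct a single orbit that is unbounded in $H^s$. To iterate the construction one would need to control the used pumps for infinite time, since they shift the frequencies of all later links. We also give no bound for $T$, because Lemma \ref{lem:dense} does not estimate the denominators of the chain.

The hypothesis $\sigma\ne1$ enters through the coupling $\mu=\sigma(\sigma-1)$. In Theorem \ref{thm:P} the hypothesis $p\ge2$ is needed for links to exist, since \eqref{link} has no solution in distinct numbers when $p=1$. So the construction fails precisely for the two integrable equations. We do not know whether Theorem \ref{thm:P} holds for $1<s\le p+1$.

\section{Heuristic arguments on the size of the carrier}\label{sec:heur}

This section is not used in the proofs. With pumps of unit amplitude, the square of the $H^s$ norm is about $\varrho+\theta^{s-1}R^{2s}$ at the start and about $\varrho R^{2s}$ at the end. Large growth thus requires $\varrho\gg\theta^{s-1}$. The range of $s$ is decided by how heavy a carrier the chain can transport.

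The limitation comes from the pumps. When a mass $F$ has crossed a link, the pumps of that link are no longer balanced, and the link is detuned. The detuning changes the wave number of the carrier along the chain, and it acts for a time of order $\theta^{-1}$. In case (P) the shifts of the pumps add up, and they are amplified by the total mass, as in \eqref{detP}. This forces $\varrho\lesssim\theta^p$, hence $s>p+1$.

In case (D) the shift of a mode is proportional to its frequency, and the two pumps of a link have almost opposite frequencies. The detuning is then only of order $\theta F$. Over the whole passage it changes the wave number by $O(\varrho)$, which is small but does not tend to zero with $\theta$. The carrier therefore becomes rapidly oscillating in $j$, and a direct estimate of its discrete derivative does not close.

The function $\Gamma$ removes this oscillation. If $W_j$ varies slowly, \eqref{W} says that it rotates with the local frequency $\Re(g_{j-1}+g_j)+\Phi_j$. To leading order, the increment of this frequency across a link is
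\[
\theta k_j\big(2\mu\Re\Gamma(F_j)-\sigma^2(F_j-\beta)\big)
\]
for any choice of $\Gamma$ with $|\Gamma|^2=G$. The choice \eqref{Gamma} makes it vanish. All parts of the packet then rotate at nearly the same rate, and the packet keeps a smooth envelope.

\appendix
\section{Density of nondegenerate chains}\label{sec:app}

We prove Lemma \ref{lem:dense}. Fix $L$. The first equation in \eqref{link} expresses $k_{j+1}-\pi_{j,1}$ in terms of $k_j$ and $\pi_{j,2},\dots,\pi_{j,q}$, and this number is nonzero. Dividing the second equation by it, we express $k_{j+1}+\pi_{j,1}$ in the same terms. Thus the chains of length $L$ form a manifold $\mathcal C$, parametrized by rational functions over $\mathbb Q$ of the free variables $k_0$ and $\pi_{j,l}$, $l\ge2$. In particular rational chains are dense in $\mathcal C$. The $2L$ constraints \eqref{link} have independent differentials, because $\pi_{j,1}\ne\pi_{j,2}$.

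We regard $\lambda$ as a function of the labels, and the frequencies $n$ as coordinates. There are finitely many $\lambda\ne0$ with $\sum|\lambda_n|\le q+1$. For each of them consider
\[
f_\lambda=\sum\lambda_nn^2-n_*^2,\qquad n_*=\sum\lambda_nn .
\]
We claim that if $f_\lambda$ vanishes on a nonempty open subset of $\mathcal C$, then $\lambda=e_m$ or $\lambda=e_m\pm r^j$ for some label $m$ and some $j$. For such $\lambda$ we have $n_*=m$ on every chain, by \eqref{link}. For all other $\lambda$ the zero set of $f_\lambda$ is then closed and nowhere dense. So the nondegenerate chains contain an open dense subset of $\mathcal C$, and the lemma follows.

To prove the claim, fix a chain in the open set. By the Lagrange multiplier rule, there are real affine functions $\ell_0,\dots,\ell_{L-1}$ of one variable such that
\begin{equation}\label{lag}
\lambda_n(n-n_*)=\sum_jr^j_n\,\ell_j(n)\qquad\text{for all }n\in\Lambda .
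\end{equation}
Call the $j$th link \emph{active} if $\ell_j\not\equiv0$. In that case $\ell_j$ has at most one zero.

Suppose that no link is active. Then $\lambda$ is supported at the single point $n_*$. Since $n_*=\lambda_{n_*}n_*\ne0$, we get $\lambda=e_{n_*}$.

Suppose that at least two links are active. The first and the last of them each contain $q+1$ points that lie in no other active link. By \eqref{lag}, $\lambda$ is nonzero at no fewer than $q$ points of each of these two disjoint sets. This is impossible, since $2q>q+1$.

Suppose finally that only the $j$th link is active. By \eqref{lag}, $\lambda$ is nonzero at no fewer than $q+1$ of its $q+2$ points. So $\lambda_n=\pm1$ at exactly $q+1$ of them, $\lambda$ vanishes everywhere else, and $\ell_j$ vanishes at the remaining point $m$ of the link. At the $q+1\ge3$ points of the support,
\[
\ell_j(n)=r^j_n\lambda_n(n-n_*),\qquad r^j_n\lambda_n=\pm1 .
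\]
Two of these points carry the same sign $\varsigma$, so $\ell_j(y)=\varsigma(y-n_*)$ for all $y$. It follows that $m=n_*$, and that $\lambda_n=\varsigma r^j_n$ for $n\ne m$. Since $\sum r^j_nn=0$, we have $m=n_*=-\varsigma r^j_mm$. Hence $\varsigma r^j_m=-1$ and $\lambda=e_m+\varsigma r^j$. \qed

\end{document}
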